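# A proof of Bareket's conjecture for simply connected planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every attractive Robin parameter, the disk uniquely maximises the lowest eigenvalue of the Robin Laplacian among bounded simply connected planar Lipschitz domains of given area. This settles Bareket's 1977 conjecture for simply connected domains; it is known to fail for annuli. We also prove a stability estimate that has the optimal exponent and is uniform in the parameter.

## 1. Introduction

For a bounded Lipschitz domain $\Omega\subset\mathbb R^2$ and $\beta>0$, let
$$
\lambda_1(\Omega,\beta)=\min_{0\ne u\in H^1(\Omega)}\frac{\int_\Omega|\nabla u|^2-\beta\int_{\partial\Omega}u^2}{\int_\Omega u^2}.
$$
The semiclassical Robin Laplacian studied by Kachmar, Keraval and Raymond [KKR] has ground state energy $h^2\lambda_1(\Omega,h^{-1/2})$. Their work and its predecessors describe how the geometry of the boundary governs the negative spectrum as $h\to0$. The basic non-asymptotic question in this subject is Bareket's [B]: at fixed area, does the disk maximise $\lambda_1(\Omega,\beta)$?

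### Previous results

Freitas and Krejčiřík [FK] showed that annuli beat the disk for large $\beta$. The conjecture has remained open for simply connected domains, where it is supported by the computations of Antunes, Freitas and Krejčiřík [AFK]. See [GKP, S] for its status in 2026. The following was known.

* **Bounded coupling.** The inequality holds for all planar domains when $\beta|\Omega|^{1/2}$ is small [FK]. The preprint [T] determines the sharp threshold for that class. Small coupling for convex domains in any dimension is treated in [GKP].
* **Domains near a disk.** The disk is a local maximiser [FNT].
* **A fixed smooth domain and large coupling.** One has $\lambda_1=-\beta^2-\kappa_{\max}\beta+o(\beta)$, where $\kappa_{\max}$ is the maximal curvature [EMP, PP]. For simply connected domains, the Pestov–Ionin inequality $\kappa_{\max}\ge(\pi/|\Omega|)^{1/2}$ then gives the conjecture for $\beta\ge\beta_0(\Omega)$; see [HT, P].
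* **Fixed perimeter.** The weaker comparison with the disk of equal perimeter holds for all $\beta$ [AFK]. See [BFNT, I] for higher dimensions.

To my knowledge, the fixed-area inequality for all $\beta$ was open even for convex planar domains.

### New results

**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be a bounded simply connected Lipschitz domain, and let $\Omega^*$ be a disk of the same area. For every $\beta>0$,*
$$\lambda_1(\Omega,\beta)\le\lambda_1(\Omega^*,\beta),$$
*with equality if and only if $\Omega$ is a disk.*

In fact one can compare $\Omega$ with a smaller disk whose radius does not depend on $\beta$. Let $\varrho$ be the inradius of $\Omega$, and define $R=R(\Omega)\ge\varrho$ by
$$
|\Omega|=\pi R^2+\frac{\pi}{250}(R-\varrho)^2. \tag{1}
$$
If $\Omega$ is not a disk, then $R>\varrho$ and $\pi R^2<|\Omega|$.

**Theorem 2.** *For $\Omega$ as in Theorem 1 and every $\beta>0$, we have $\lambda_1(\Omega,\beta)\le\lambda_1(B(0,R),\beta)$.*

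The exponent in $(R-\varrho)^2$ is optimal. Indeed, $\lambda_1\sim-\beta|\partial\Omega|/|\Omega|$ as $\beta\to0$, so any radius that works for all $\beta$ is at least $2|\Omega|/|\partial\Omega|$. For an ellipse of area $\pi$ and inradius $1-\varepsilon$, this lower bound is $1-O(\varepsilon^2)$.

The companion conjecture for convex bodies in dimension at least three is not addressed here.

Let $I_0,I_1$ be the modified Bessel functions. Both theorems follow by approximation and scaling from the next statement.

**Proposition 3.** *Let $\Omega$ be bounded by a regular real-analytic Jordan curve $\Gamma$. Let $R=R(\Omega)$ and $\sigma=I_1(R)/I_0(R)$. There is a Lipschitz function $U$ on $\overline\Omega$ with $1\le U\le e^RI_0(R)$ and $|\nabla U|\le U$ such that*
$$
Q(U):=\int_\Omega(|\nabla U|^2+U^2)-\sigma\int_\Gamma U^2\le0 .
$$

### The idea

Test functions that depend only on the distance to the boundary [PW, FK, AFK] lead to a comparison with an annulus. They also miss the concentration of the ground state at points of large curvature, which the effective Hamiltonian in [KKR] describes.

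We cut from $\Omega$ some *pockets* lying beyond maximal inscribed disks. On the remaining core we use a function of the distance to its boundary. In each pocket we let the test function grow exponentially. No pocket increases the relevant energy.

The medial axis of a simply connected domain is a tree, and two leaves of a suitably pruned subtree provide two pockets of a prescribed depth. If their disks have radii $R-D_1$ and $R-D_2$, these pockets gain a multiple of $D_1^2+D_2^2$. The core loses at most a slightly smaller multiple of $2D_1D_2$. The use of the leaves is inspired by the cut-locus approach to the Pestov–Ionin theorem [HT].

### Two quoted facts

A *maximal disk* of $\Omega$ is an open disk in $\Omega$ contained in no larger one. The *medial axis* is the set of centres of maximal disks.

**(F1)** [CCM] The medial axis of a domain bounded by a regular analytic Jordan curve is a connected graph with finitely many vertices and edges, and is a strong deformation retract of the domain. Hence it is a compact finite tree.

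**(F2)** [SN, H] Let a Jordan domain have smooth boundary of length $L$. For almost every $t$ between $0$ and the inradius, the set of its points at distance $t$ from the boundary has length at most $L-2\pi t$.

Fact (F2) extends to $C^1$ boundaries. By the coarea formula, it says that $\int\varphi(\delta)\le\int\varphi(t)(L-2\pi t)\,dt$, where $\delta$ is the distance to the boundary and $\varphi\ge0$ is any continuous function with compact support between $0$ and the inradius. This inequality passes to $C^1$ limits of the curve.

## 2. Bessel function estimates

Define
$$
W=I_0^2+I_1^2,\qquad Z=I_0^2-I_1^2,\qquad C(x)=\frac{I_0(x)I_1(x)}x,\qquad \Lambda=Z-C .
$$
The function $W$ is increasing on $[0,\infty)$ and $W(0)=1$. From $I_0'=I_1$ and $(xI_1)'=xI_0$ we get
$$
\int_0^xW(t)\,dt=xZ(x),\qquad \int_0^xtW(t)\,dt=x^2C(x),\qquad \Big(\frac{I_1}{I_0}\Big)'=\frac{\Lambda}{I_0^2}. \tag{2}
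$$
Put $z=x^2/4$, $b_n=(2n)!/(n!)^4$ and $c_n=b_n/(2(n+1)^2)$. The product formula [DLMF, 10.31.3] gives
$$
I_0^2=\sum_{n\ge0} b_nz^n,\quad Z=\sum_{n\ge0}(2n+2)c_nz^n,\quad C=\sum_{n\ge0}(2n+1)c_nz^n,\quad \Lambda=\sum_{n\ge0} c_nz^n .
$$
In particular, $\Lambda$ is positive and increasing, and $I_1<I_0$. The first coefficients are
$$
(c_0,\dots,c_5)=\Big(\frac12,\ \frac14,\ \frac1{12},\ \frac5{288},\ \frac7{2880},\ \frac7{28800}\Big).
$$
From now on, $C$ and $\Lambda$ without an argument mean $C(R)$ and $\Lambda(R)$. We set
$$M=1+\tfrac4{15}C .$$

**Lemma 4.** *For every $R>0$ the following hold.*

(a) *If $R\le2$, then $\Lambda\le7/8$. If $R\ge2$, then $2\Lambda\le C$ and $M\le C$.*

(b) $R^2\Lambda\le\frac7{10}I_0(R)^2$.

(c) $\int_0^R(M-W(x))_+\,dx\le R(M-\Lambda)$. *In particular, $M\ge\Lambda$.*

*Proof.* Let $z=R^2/4$.

(a) For $n\ge1$ we have $c_{n+1}/c_n=\frac{2(2n+1)}{(n+1)(n+2)^2}\le\frac13$. Thus $\Lambda\le\frac12+\frac38$ when $z\le1$. When $z\ge1$,
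$$C-2\Lambda=\sum(2n-1)c_nz^n\ge-\tfrac12+\tfrac14+\tfrac14=0.$$
In that case also $C\ge\frac12+\frac34+\frac5{12}=\frac53$, which gives $M\le C$.

(b) We have $4c_{n-1}=\frac n{2n-1}b_n$. Using $z^3\ge\frac{27}4(z-1)$, we obtain
$$
\begin{aligned}
\tfrac7{10}I_0(R)^2-R^2\Lambda&=\sum_{n\ge0}\Big(\frac7{10}-\frac n{2n-1}\Big)b_nz^n\\
&\ge\frac7{10}-\frac{3z}5+\frac{z^2}{20}+\frac{z^3}{18}\ \ge\ \frac{2z^2-9z+13}{40}>0 .
\end{aligned}
$$

(c) Since $W$ is increasing, (2) shows that the left side equals $\xi R\,(M-Z(\xi R))$ for some $\xi\in[0,1]$. It therefore suffices to prove that
$$
S:=(1-\xi)M+\xi Z(\xi R)-\Lambda=1-\xi+\sum_{n\ge0}c_n\,g_n(\xi)\,z^n
$$
is nonnegative, where
$$g_n(\xi)=\tfrac4{15}(2n+1)(1-\xi)+(2n+2)\xi^{2n+1}-1 .$$
The term of $S$ independent of $z$ is $\frac12+\frac2{15}(1-\xi)\ge\frac12$.

For $n\ge1$, the function $g_n$ is convex on $[0,1]$. Its minimum point $\xi_n$ and minimum value are given by
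$$
\xi_n^{2n}=\frac2{15(n+1)},\qquad g_n(\xi_n)=\tfrac4{15}\big(1+2n(1-\xi_n)\big)-1 .
$$
For $n\ge6$ we have $(1-\frac3{2n})^{2n}\ge0.7^{10}>\frac1{45}>\xi_n^{2n}$. Hence $2n(1-\xi_n)>3$ and $g_n>0$, so these terms may be dropped.

For the remaining terms,
$$\xi_1<0.26,\quad \xi_2<0.46,\quad \xi_3<0.568,\quad \xi_4<0.636,\quad \xi_5<0.684,$$
and $\xi_3,\xi_4,\xi_5>\frac12$. On each half of $[0,1]$, the minimum of $g_n$ is $g_n(\xi_n)$ if that half contains $\xi_n$, and is $g_n(\frac12)$ otherwise. This gives the following lower bounds.

| | $g_1$ | $g_2$ | $g_3$ | $g_4$ | $g_5$ |
|---|---|---|---|---|---|
| $\xi\le1/2$ | $-0.34$ | $-0.16$ | $-1/240$ | $0.2$ | $0.46$ |
| $\xi\ge1/2$ | $-0.1$ | $-7/48$ | $-0.0425$ | $0.043$ | $0.109$ |

Substitute $z=4v$ in the first case and $z=6v$ in the second. Rounding the coefficients down gives $100S\ge q(v)$, where respectively
$$
\begin{aligned}
q(v)&=50-34v-22v^2-v^3+12v^4+11v^5,\\
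q(v)&=50-15v-44v^2-16v^3+13v^4+20v^5 .
\end{aligned}
$$
For $v\ge0$, Bernoulli's inequality gives $v^j\le1+\frac j3(v^3-1)$ when $j\le3$, and the reverse inequality when $j\ge3$. In view of the signs of the coefficients,
$$q(v)\ge q(1)+\tfrac13q'(1)(v^3-1).$$
The pair $(q(1),q'(1))$ is $(16,22)$ in the first case and $(8,1)$ in the second. So $q(v)>0$ in both cases. ∎

## 3. Pruning the medial axis

If $\Omega=B(a,R)$, Proposition 3 holds with $U(p)=I_0(|p-a|)$. In Sections 3–5 we therefore assume that $\Omega$ is as in Proposition 3 and is not a disk.

Let $\mathcal T$ be the medial axis. For $a\in\mathcal T$, let $B_a$ be the maximal disk centred at $a$, and let $r(a)=\operatorname{dist}(a,\Gamma)$ be its radius. Put
$$D(a)=R-r(a)\ge R-\varrho>0 .$$

The disks in $\Omega$ whose boundaries contain a given point $y\in\Gamma$ are nested. So $y$ lies on the boundary of exactly one maximal disk; call its centre $m(y)$. The map $m:\Gamma\to\mathcal T$ is onto. It is continuous because its graph is closed and $\mathcal T$ is compact. Each contact set $m^{-1}(a)=\Gamma\cap\partial B_a$ is finite, since $\Gamma$ is analytic and is not a circle.

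A *pocket of $a$* is a component $P$ of $\Omega\setminus\overline{B_a}$. Pockets of $a$ correspond bijectively to the open arcs $\gamma$ forming $\Gamma\setminus m^{-1}(a)$. The boundary of $P$ consists of $\overline\gamma$ and an open arc $\alpha\subset\Omega$ of $\partial B_a$ with the same endpoints. At each endpoint, $\alpha$ and $\gamma$ leave in the same direction. The *depth* of $P$ is
$$\max_{p\in\overline P}|p-a|-r(a)=\max_{y\in\overline\gamma}|y-a|-r(a).$$

Let $b\in\mathcal T\setminus\{a\}$. The set $B_b\setminus\overline{B_a}$ is nonempty and connected, so it lies in one pocket of $a$. Its closure contains every contact point of $b$, and none of these lies in $\overline{B_a}$. Consequently, for a pocket $P$ of $a$ with outer arc $\gamma$,
$$
B_b\cap P\ne\emptyset\iff b\in m(\gamma),\qquad\text{and}\qquad m^{-1}(m(\gamma))=\gamma. \tag{3}
$$
The sets $m(\gamma)$ are therefore disjoint and connected, and they have compact complements $m(\Gamma\setminus\gamma)$ in $\mathcal T$. So they are exactly the components of $\mathcal T\setminus\{a\}$.

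**Lemma 5.** *There are pairwise disjoint pockets $P_1,\dots,P_J$, with $J\ge2$, of points $a_1,\dots,a_J\in\mathcal T$, bounded by arcs $\gamma_j,\alpha_j$, with the following properties.*

(i) *The depth of $P_j$ is at most $\frac56D(a_j)$, with equality for $j=1,2$.*

(ii) *Replacing each $\gamma_j$ by $\alpha_j$ turns $\Gamma$ into a $C^1$, piecewise analytic Jordan curve $\Gamma'$, which bounds $\Omega'=\Omega\setminus\bigcup_j\overline{P_j}$.*

(iii) *Let $L'$ be the length of $\Gamma'$, let $\delta=\operatorname{dist}(\cdot,\Gamma')$ on $\Omega'$, and let $\ell(t)=\mathcal H^1(\{\delta=t\})$. There is $r_*>0$ such that*
$$
\begin{aligned}
\ell(t)&=L'-2\pi t &&\text{for }0<t<r_*,\\
\ell(t)&\ge2\pi(r(a_1)-t)_++2\pi(r(a_2)-t)_+ &&\text{for }t>r_* .
\end{aligned}
$$

*Proof.* **Step 1: a minimal subtree.** By a subtree we mean a nonempty compact connected subset $\mathcal T'\subset\mathcal T$. Let $\Pi:\mathcal T\to\mathcal T'$ be the nearest-point retraction in the path metric of the tree. Put $d(a)=r(a)+\frac56D(a)$, so that $r(a)<d(a)<R$. Call $\mathcal T'$ *admissible* if
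$$
|y-\Pi(m(y))|\le d\big(\Pi(m(y))\big)\qquad\text{for all }y\in\Gamma .
$$
The whole tree is admissible. The intersection of a decreasing chain of admissible subtrees is admissible, because the retractions converge pointwise. By Zorn's lemma there is a minimal admissible subtree $\mathcal T'$.

This subtree is not a single point $a$. Otherwise $\Omega\subset B(a,d(a))$, contrary to $|\Omega|\ge\pi R^2$.

The set $\mathcal T\setminus\mathcal T'$ has finitely many components. Each is a component of $\mathcal T\setminus\{a_j\}$ for some $a_j\in\mathcal T'$. It therefore equals $m(\gamma_j)$, where $\gamma_j$ is the outer arc of a pocket $P_j$ of $a_j$. Admissibility says that $P_j$ has depth at most $\frac56D(a_j)$.

**Step 2: every leaf has a pocket of full depth.** Let $a$ be a leaf of $\mathcal T'$, and consider the compact set $F=\{y\in\Gamma:\Pi(m(y))=a\}$. Suppose that $|y-a|<d(a)$ on $F$.

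Remove from $\mathcal T'$ a short arc $[a,a')$ such that $(a,a']$ contains no vertex of $\mathcal T$. The value of $\Pi(m(y))$ changes, to $a'$, only for $y\in F\cup m^{-1}([a,a'])$. These compact sets decrease to $F$ as $a'\to a$. By continuity, the smaller subtree is admissible when $a'$ is close to $a$. This contradicts minimality.

Thus $|y-a|=d(a)$ for some $y\in F$. Since $d(a)>r(a)$, we have $m(y)\ne a$. Hence $y\in\gamma_j$ for some $j$ with $a_j=a$, and this pocket has depth exactly $\frac56D(a)$.

Let $a_*$ minimise $r$ on $\mathcal T'$, and put $r_*=r(a_*)$. Choose two distinct leaves of $\mathcal T'$ such that the closed arc joining them contains $a_*$. Label these leaves $a_1,a_2$ and their pockets of full depth $P_1,P_2$. This proves (i).

**Step 3: the core.** Every point of $\Omega$ lies in a maximal disk, and the sets $m(\gamma_j)$ are disjoint. By (3), the pockets $P_j$ are pairwise disjoint and miss $B_b$ for every $b\in\mathcal T'$.

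The open arcs $\alpha_j$ are also pairwise disjoint. Indeed, near a point of $\alpha_j$, the pocket $P_j$ coincides with the exterior of $\overline{B_{a_j}}$, and the exteriors of two disks meet in every neighbourhood of a common boundary point.

Each $\alpha_j$ has distinct endpoints, because $\mathcal T\setminus\{a_j\}$ has at least two components. Cutting off the pockets along these disjoint arcs, which are tangent to $\Gamma$, gives (ii). Moreover, $B_b\subset\Omega'$ for every $b\in\mathcal T'$, and every point of $\Gamma'$ lies on the boundary of one of these disks.

**Step 4: the parallel curves.** By Step 3, $\Omega'$ has an interior tangent disk of radius $r_*$ at every boundary point. Let $\nu$ be the outward normal of $\Gamma'$, and let $\kappa\le1/r_*$ be its curvature. For $t<r_*$, the map $y\mapsto y-t\nu(y)$ is a bijection from $\Gamma'$ onto $\{\delta=t\}$. Hence
$$\ell(t)=\int_{\Gamma'}(1-t\kappa)\,ds=L'-2\pi t .$$

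Now let $t>r_*$. If $r(a_i)>t$, the component $O_i$ of $\{\delta>t\}$ containing $a_i$ contains a disk of radius $r(a_i)-t$. Its boundary lies in $\{\delta=t\}$ and has length at least $2\pi(r(a_i)-t)$. It remains to show that $\overline{O_1}$ and $\overline{O_2}$ are disjoint when both radii exceed $t$.

For $p\in\Omega$, put $\Psi(p)=m(y)$, where $y\in\Gamma$ is a nearest point to $p$. This is well defined: if $p$ has several nearest points, then $p\in\mathcal T$ and $m(y)=p$ for each of them. The map $\Psi$ is continuous by compactness. It fixes $\mathcal T$ and satisfies $r(\Psi(p))\ge\operatorname{dist}(p,\Gamma)$.

If $\overline{O_1}$ met $\overline{O_2}$, there would be a path from $a_1$ to $a_2$ in the open set $\{\delta>r_*\}$. Since $\operatorname{dist}(\cdot,\Gamma)\ge\delta$, its image under $\Psi$ would join $a_1$ to $a_2$ in the tree $\mathcal T$ while avoiding $a_*$. This is impossible. ∎

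## 4. The gain from a pocket

**Lemma 6.** *Let $P$ be one of the pockets of Lemma 5, with centre $a$ and arcs $\gamma,\alpha$. Write $r=r(a)$ and $D=D(a)$. On $\overline P$ put*
$$U(p)=I_0(R)\,e^{\sigma(|p-a|-r)} .$$
*Then*
$$
\mathcal G(P):=\int_P(|\nabla U|^2+U^2-\Lambda)-\sigma\int_\gamma U^2+\sigma I_0(R)^2|\alpha|\le0 .
$$
*If the depth of $P$ equals $\frac56D$, then $\mathcal G(P)\le-\pi KCD^2$, where $K=(5/12)^{3/2}=0.26895\ldots$*

*Proof.* Put $H=\frac56D$ and
$$\mu=\frac{\Lambda}{I_0(R)^2}=1-\sigma^2-\frac\sigma R .$$
For $0\le\eta\le H$, write $\rho=r+\eta\le R$ and define
$$
G(\eta)=e^{2\sigma\eta},\qquad
\Phi(\eta)=\sigma r+\int_0^\eta\big((1+\sigma^2)G(t)-\mu\big)(r+t)\,dt,\qquad
E=\sigma\rho G-\Phi .
$$
Then $\Phi>0$ and $E(0)=0$. Differentiating gives
$$
E'=\big(\sigma-(1-\sigma^2)\rho\big)G+\mu\rho=\frac\sigma R(D-\eta)G-\mu\rho(G-1).
$$
By Lemma 4(b), $\mu\rho\le\frac7{10R}$. Also, $\int_0^\eta(G-1)\,dt=2\sigma\int_0^\eta(\eta-t)G(t)\,dt$. Therefore
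$$
E(\eta)\ge\frac\sigma R\int_0^\eta G(t)\Big(D-\frac75\eta+\frac25t\Big)dt .
$$
Both factors in the integrand increase with $t$. The first is at least $1$, and the second has mean $D-\frac65\eta\ge0$. Chebyshev's integral inequality gives
$$
E\ge E_0:=\frac\sigma R\,\eta\Big(D-\frac65\eta\Big)\ge0 .
$$

We may thus define $N=(\sigma^2G^2-\Phi^2/\rho^2)^{1/2}$. Since $\eta\le\rho$ and $D-\eta=R-\rho$, we have $E_0\le\frac\sigma R\rho(R-\rho)$. It follows that $2\sigma\rho-E_0\ge2\sigma\rho^2/R$. Using $E_0\le E\le\sigma\rho G$, we obtain
$$
N^2=\frac{E(2\sigma\rho G-E)}{\rho^2}\ge\frac{E_0(2\sigma\rho-E_0)}{\rho^2}\ge\frac{2\sigma}RE_0=\frac{12}5\frac{\sigma^2}{R^2}\,\eta(H-\eta). \tag{4}
$$

Now regard $\eta=|p-a|-r$ as a function on $\overline P$, and let $\omega=(p-a)/|p-a|$. The field $(\Phi/\rho)\,\omega$ has divergence $(1+\sigma^2)G-\mu$. Its outward flux through $\alpha$ is $-\sigma|\alpha|$. By Green's theorem,
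$$
\frac{\mathcal G(P)}{I_0(R)^2}=\int_\gamma\Big(\frac\Phi\rho\,\omega\cdot\nu-\sigma G\Big)ds ,
$$
where $\nu$ is the outward normal. Along $\gamma$ we have $(\omega\cdot\nu)^2+(d\eta/ds)^2=1$. The Cauchy–Schwarz inequality therefore gives
$$
\frac{\mathcal G(P)}{I_0(R)^2}\le-\int_\gamma N(\eta)\Big|\frac{d\eta}{ds}\Big|\,ds\le0 .
$$
If the depth is $H$, then $\eta$ runs from $0$ to $H$ and back to $0$ along $\gamma$. By (4), the last integral is at least
$$
2\int_0^HN\,d\eta\ge2\sqrt{\frac{12}5}\,\frac\sigma R\,\frac{\pi H^2}8=\pi K\frac\sigma RD^2 .
$$
Since $\sigma I_0(R)^2/R=C$, the claim follows. ∎

## 5. Proof of Proposition 3

Put
$$X=|\Omega|-\pi R^2=\frac\pi{250}(R-\varrho)^2 .$$
If $R>2$, take the core $\Omega'$ and the pockets from Lemma 5. If $R\le2$, take $\Omega'=\Omega$ and no pockets. In both cases define $L'$, $\delta$ and $\ell$ as in Lemma 5(iii). Note that $\delta\le\varrho<R$.

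Set $U=I_0(R-\delta)$ on $\overline{\Omega'}$, and define $U$ on the pockets as in Lemma 6. Both definitions give $I_0(R)$ on each $\overline{\alpha_j}$. Thus $U$ is continuous, with $1\le U\le e^RI_0(R)$ and $|\nabla U|\le U$. It is Lipschitz because $\Gamma$ is smooth.

### An exact formula for the energy

Write $L'=2\pi(R+\varepsilon)$, where $\varepsilon$ may have either sign. For $0<x<R$ define
$$
\Delta(x)=L'-2\pi(R-x)-\ell(R-x)=2\pi(\varepsilon+x)-\ell(R-x).
$$
By (F2), for almost every $x$,
$$
0\le\ell(R-x)\le2\pi(\varepsilon+x)_+ . \tag{5}
$$
By the coarea formula,
$$
\int_0^R\Delta\,dx=2\pi\varepsilon R+\pi R^2-|\Omega'|\ge2\pi\varepsilon R-X. \tag{6}
$$
The identities (2) give
$$
\int_0^R(W(x)-\Lambda)\,2\pi(\varepsilon+x)\,dx=RCL'-\Lambda\pi R^2 .
$$
On $\Omega'$ we have $|\nabla U|^2+U^2=W(R-\delta)$ almost everywhere, and $RC=\sigma I_0(R)^2$. So the coarea formula yields
$$
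\int_{\Omega'}(|\nabla U|^2+U^2-\Lambda)-\sigma I_0(R)^2L'=\mathcal J-\Lambda\pi R^2,
$$
where
$$\mathcal J:=\int_0^R(\Lambda-W(x))\,\Delta(x)\,dx .$$
When we add the quantities $\mathcal G(P_j)$, the terms on the arcs $\alpha_j$ cancel. We obtain
$$
Q(U)=\mathcal J+\Lambda X+\sum_j\mathcal G(P_j). \tag{7}
$$

### The case $R\le2$

Here $\Omega'=\Omega$, so the isoperimetric inequality gives $\varepsilon\ge0$. Then $\Delta\ge0$ by (5). For $x<R-\varrho$ we have $\ell(R-x)=0$, hence $\Delta(x)\ge2\pi x$. Lemma 4(a) gives $\Lambda-W\le-\frac18$ and $\Lambda<1$. Therefore
$$Q(U)\le-\frac\pi8(R-\varrho)^2+X\le0 .$$

### The case $R>2$

Let $D_i=D(a_i)$ for $i=1,2$, and put
$$
\tau(x)=x-(x-D_1)_+-(x-D_2)_+=\min\{x,\ D_1,\ D_2,\ D_1+D_2-x\}.
$$
Lemma 5(iii) gives $\Delta(x)=0$ when $R-x<r_*$, and $\Delta(x)\le2\pi(\varepsilon+\tau(x))$ when $R-x>r_*$. Hence, almost everywhere,
$$
\Delta\le2\pi(\varepsilon+\tau)_+ . \tag{8}
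$$
Computing the area of a trapezoid gives
$$
\int_0^\infty(\tau-w)_+\,dx=(D_1-w)(D_2-w)\qquad\text{for }0\le w\le\min(D_1,D_2). \tag{9}
$$
We claim that
$$
\mathcal J\le2\pi(M-1)D_1D_2+(M-\Lambda)X. \tag{10}
$$

*Suppose first that $\varepsilon\ge0$.* By (5) and (8), $0\le\Delta\le2\pi(\varepsilon+\tau_+)$. Using (6), $M\ge\Lambda$ and $W\ge1$, we get
$$
\begin{aligned}
\mathcal J&=\int_0^R(M-W)\Delta\,dx-(M-\Lambda)\int_0^R\Delta\,dx\\
&\le2\pi\varepsilon\Big[\int_0^R(M-W)_+\,dx-R(M-\Lambda)\Big]+2\pi(M-1)\int_0^\infty\tau_+\,dx+(M-\Lambda)X .
\end{aligned}
$$
The bracket is nonpositive by Lemma 4(c). Now (9) with $w=0$ gives (10).

*Suppose next that $\varepsilon=-w<0$.* By Lemma 5(iii)'s construction, $\Omega'$ contains $B_{a_i}$ (Step 3 of that proof), so $L'\ge2\pi r(a_i)$. This means that $w\le D_i$ for $i=1,2$.

On $(0,w)$, (5) gives $\Delta(x)=-2\pi(w-x)$. By (2), the monotonicity of $\Lambda(\cdot)$ and Lemma 4(a),
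$$
\int_0^w(\Lambda-W)\Delta\,dx=2\pi w^2\Big(\Lambda(w)-\frac\Lambda2\Big)\le\pi w^2\Lambda\le\frac\pi2w^2C\le2\pi(M-1)w^2 .
$$
On $(w,R)$ we have $0\le\Delta\le2\pi(\tau-w)_+$ and $\Lambda-W\le M-1$. Thus (9) gives
$$
\mathcal J\le2\pi(M-1)\big[w^2+(D_1-w)(D_2-w)\big]\le2\pi(M-1)D_1D_2 ,
$$
where the last step uses $2w\le D_1+D_2$. This proves (10).

Finally, insert (10) and Lemma 6 into (7). Use $M-1=\frac4{15}C$, $M\le C$ and $D_i\ge R-\varrho$. Since $K-\frac4{15}>\frac1{500}$, we obtain
$$
\begin{aligned}
Q(U)&\le\tfrac{8\pi}{15}CD_1D_2+MX-\pi KC(D_1^2+D_2^2)\\
&\le C\Big[X-2\pi\big(K-\tfrac4{15}\big)D_1D_2\Big]\\
&\le C\Big[X-\frac\pi{250}(R-\varrho)^2\Big]=0 .
\end{aligned}
$$
This proves Proposition 3. ∎

## 6. Proofs of Theorems 1 and 2

**Passage to Lipschitz domains.** Let $\Omega$ be a bounded simply connected Lipschitz domain. Let $\zeta$ be a periodic arclength parametrisation of its boundary, and let $\zeta_n$ be the Fejér means of $\zeta$. These are analytic and satisfy $|\zeta_n'|\le1$. Moreover, $\zeta_n\to\zeta$ uniformly and $\zeta_n'\to\zeta'$ in $L^1$.

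The boundary is locally a Lipschitz graph. So the parameter circle is covered by finitely many open intervals, on each of which $\zeta'\cdot v\ge c>0$ almost everywhere for some fixed unit vector $v$. For large $n$, we have $\zeta_n'\cdot v\ge c/2$ on slightly smaller intervals that still cover the circle. Together with uniform convergence, this shows that the $\zeta_n$ are regular embeddings with uniformly bounded bi-Lipschitz constants.

Let $\Omega_n$ be the domain bounded by $\zeta_n$. By continuity of winding numbers, each compact subset of $\Omega$ eventually lies in $\Omega_n$, and each compact subset of $\mathbb R^2\setminus\overline\Omega$ eventually misses $\Omega_n$. Hence $|\Omega_n\triangle\Omega|\to0$, the inradii converge, and $R(\Omega_n)\to R(\Omega)$.

Let $U_n$ be the function given by Proposition 3 on $\Omega_n$. Any two points of $\overline{\Omega_n}$ can be joined in $\overline{\Omega_n}$ by a path whose length is at most a fixed multiple of their distance. To see this, follow the segment between them, and use the shorter boundary arc between its first and last boundary points. The $U_n$ are therefore uniformly bounded and uniformly Lipschitz.

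Extend them to $\mathbb R^2$ with the same bounds. A subsequence converges locally uniformly to a Lipschitz function $U\ge1$, and the gradients converge weakly in $L^2(\Omega)$. The integrals of $U_n^2$ over $\Omega_n$ and $\partial\Omega_n$ converge to those of $U^2$ over $\Omega$ and $\partial\Omega$. Also, $\int_\Omega|\nabla U|^2\le\liminf\int_{\Omega_n}|\nabla U_n|^2$. With $R=R(\Omega)$, we conclude that
$$
\int_\Omega(|\nabla U|^2+U^2)\le\frac{I_1(R)}{I_0(R)}\int_{\partial\Omega}U^2 .
$$

**Scaling.** For $k>0$ we have $R(k\Omega)=kR(\Omega)$. Applying the last inequality to $k\Omega$ and rescaling gives a positive $u\in H^1(\Omega)$ with
$$
\int_\Omega(|\nabla u|^2+k^2u^2)\le k\,\frac{I_1(kR)}{I_0(kR)}\int_{\partial\Omega}u^2 . \tag{11}
$$
The ground state of the disk $B(0,R)$ is $I_0(k|p|)$, with eigenvalue $-k^2$, where $k>0$ is determined by
$$
k\,\frac{I_1(kR)}{I_0(kR)}=\beta. \tag{12}
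$$
For this $k$, inequality (11) gives $\lambda_1(\Omega,\beta)\le-k^2$. This proves Theorem 2.

By (2), the ratio $I_1/I_0$ is strictly increasing. So the solution $k$ of (12) strictly decreases with $R$, and $\lambda_1(B(0,R),\beta)$ strictly increases with $R$. If $\Omega$ is not a disk, then $\pi R(\Omega)^2<|\Omega|$, and therefore
$$\lambda_1(\Omega,\beta)\le\lambda_1(B(0,R(\Omega)),\beta)<\lambda_1(\Omega^*,\beta).$$
This proves Theorem 1. ∎

**Remark.** The same argument settles the planar simply connected case of the trace problem studied in [FNT]. For every $k>0$, (11) shows that the disk uniquely minimises, at fixed area, the best constant $A$ in $\int_{\partial\Omega}u^2\le A\int_\Omega(|\nabla u|^2+k^2u^2)$.
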